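\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newcommand*{\bra}{\langle}
\newcommand*{\ket}{\rangle}
\newcommand*{\B}{\mathcal{B}}
\newcommand*{\E}{\mathcal{E}}
\newcommand*{\J}{\mathcal{J}}
\newcommand*{\N}{\mathcal{N}}
\newcommand*{\T}{\mathcal{T}}
\newcommand*{\X}{\mathcal{X}}
\newcommand*{\Z}{\mathcal{Z}}
\renewcommand*{\H}{\mathcal{H}}
\renewcommand*{\S}{\mathcal{S}}
\newcommand*{\CC}{\mathcal{CC}}
\newcommand*{\CI}{\mathcal{CI}}
\newcommand*{\PP}{\mathbf{P}}
\newcommand*{\QQ}{\mathbf{Q}}
\newcommand*{\KH}{\mathbb{K}}
\newcommand*{\LH}{\mathbb{L}}
\newcommand*{\red}{\mathsf{r}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Index}{Index}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
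\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Baum-Connes conjecture]{The Baum-Connes conjecture for duals of $q$-deformed semisimple compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_q$, for $0<q<1$, be the $q$-deformation of a simply connected semisimple compact Lie group $G$. We show that the dual of $G_q$ has a $\gamma$-element and satisfies the Baum-Connes conjecture with arbitrary coefficients, and that $\gamma=1$ if and only if $G$ is a product of copies of $SU(2)$. The assertions about $\gamma$ hold in the whole monoidal equivalence class. In particular, an amenable torsion-free discrete quantum group can fail the strong Baum-Connes conjecture.

The positive results follow from a computation of the equivariant $KK$-type of quantum flag manifolds by means of Berezin-Toeplitz quantisation. The obstruction to $\gamma=1$ is a form of property (T) for quantum symmetric spaces of split type.
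\end{abstract}

\maketitle

\section{Introduction}

For a countable group $\Gamma$ acting on a separable $C^*$-algebra $A$, the Baum-Connes conjecture with coefficients \cite{BCH} predicts the bijectivity of the assembly map
$$
\mu_A: K^{\mathsf{top}}_*(\Gamma;A)\rightarrow K_*(\Gamma\ltimes_\red A).
$$
In the description of Meyer and Nest \cite{MN}, the left hand side is obtained by replacing $A$ with an approximation $\tilde A\rightarrow A$ built from algebras induced from finite subgroups. The group has a $\gamma$-element if $\tilde A$ splits off naturally as a direct summand of $A$, and then $\mu_A$ is split injective. If $\tilde A\cong A$ for all $A$ one says that $\gamma=1$, or that the strong Baum-Connes conjecture holds. This is the case for all amenable groups, by the theorem of Higson and Kasparov \cite{HK}.

These notions make sense for torsion-free discrete quantum groups \cite{Meyer}. The strong conjecture holds for the dual of a simply connected semisimple compact Lie group $G$ by \cite{MNcompact}, and it is natural to ask about its $q$-deformation $G_q$. Voigt \cite{Voigt} proved the strong conjecture for the dual of $SU_q(2)$ and showed that it is invariant under monoidal equivalence, which settles the case of free orthogonal quantum groups. The later results on free unitary quantum groups \cite{VeV}, quantum automorphism groups \cite{Voigtaut} and free wreath products \cite{FM} rest on this rank one theorem. In higher rank, Voigt and Yuncken \cite{VY} obtained the conjecture with trivial coefficients for the dual of $SU_q(3)$ from an analytic version of the Bernstein-Gelfand-Gelfand complex. To our knowledge the other simple groups have remained open even for trivial coefficients, and so have general coefficients and the strong conjecture for $SU_q(3)$.

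We answer these questions for all $G$ and all $q\in(0,1)$. Let $\Gamma$ be a discrete quantum group whose dual is monoidally equivalent to $G_q$. Our main result, theorem \ref{main}, says that \emph{$\Gamma$ has a $\gamma$-element, that $\gamma=1$ if and only if $G$ is a product of copies of $SU(2)$, and that $\Gamma$ satisfies the Baum-Connes conjecture with arbitrary coefficients whenever it is amenable}. The last assertion applies in particular to the dual of $G_q$. Thus the Higson-Kasparov theorem, in its strong form, does not extend to quantum groups. We use Voigt's theorem for the equality $\gamma=1$ in rank one and do not reprove it. We do not decide the surjectivity of $\mu_A$ for nonamenable $\Gamma$ in higher rank.

The positive results come from an equivariant $KK$-equivalence between the quantum flag manifold and $\mathbb{C}^{|W|}$, where $W$ is the Weyl group. Instead of constructing a Fredholm module as in \cite{Voigt}, \cite{VY}, we approximate the flag manifold by matrix algebras. The obstruction to lifting this approximation to $KK$-theory vanishes because the representation ring of the maximal torus is integral over that of $G$. Such matrix approximations were obtained by Vaes and Vergnioux in rank one \cite{VaV}, and by Bhattacharjee, Giselsson and Neshveyev for $SU_q(n)$ and, subject to a conjecture on Clebsch-Gordan coefficients, in general \cite{BGN}. We derive the estimate that we need from the braiding.

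Arano has shown that the Drinfeld double of $G_q$ has property (T) in higher rank \cite{Arano}. This is a known obstacle to the method of \cite{Voigt}, but it does not directly contradict the strong conjecture for the dual of $G_q$, which is amenable. One can transport property (T) to a discrete quantum group if there is a monoidally equivalent quantum group of Kac type, but the only such situation known to us is the sporadic one in type $B_2$ which arises from the Higman-Sims graph, compare \cite{Kuperberg}. We work instead with the quantum symmetric space of split type. We prove that its counit is an isolated spherical state, which is a form of property (T) for De Commer's quantisation of the split real form of $G$ \cite{DeCommer}. The proof combines Letzter's description of the spherical functions \cite{Letzter} with a quantum version of the Mautner phenomenon. We then adapt the classical index argument by which property (T) excludes $\gamma=1$.

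Section \ref{secgq} fixes our conventions. Section \ref{secquant} contains the estimates for the quantisation of the flag manifold, and section \ref{secflag} determines its equivariant $KK$-type. The $\gamma$-element and the assembly map are treated in section \ref{secgamma}. Sections \ref{secsym} and \ref{secT}, which are independent of sections \ref{secquant}--\ref{secgamma}, deal with quantum symmetric spaces and property (T). The main theorem is completed in section \ref{secstrong}. Section \ref{secapp} draws some consequences and covers central quotients and twists of $G_q$.

We write $\LH(\E)$ and $\KH(\E)$ for the adjointable and the compact operators on a Hilbert module $\E$. Inner products are linear in the second variable, tensor products of $C^*$-algebras are minimal, and $g\circ f$ means $f$ followed by $g$, also in $KK$-theory.

\section{The quantum groups $G_q$} \label{secgq}

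This section collects standard material, for which we refer to \cite{Jantzen}, \cite{NT} and \cite{NV}.

Fix $q\in(0,1)$ and a simply connected semisimple compact Lie group $G$ of rank $r$ with maximal torus $T$. Let $\PP$ and $\QQ$ be the weight and root lattices, $\PP^+$ the set of dominant weights, $\alpha_i$ the simple roots, $\QQ^+$ the monoid they generate, $\varpi_i$ the fundamental weights and $\rho=\sum_i\varpi_i$. The longest element of $W$ is $w_0$. The invariant form is normalised so that short roots have square length $2$, and $q_\alpha=q^{(\alpha,\alpha)/2}$, $q_i=q_{\alpha_i}$.

The Hopf $*$-algebra $U=U_q(\mathfrak g)$ has the usual generators $E_i,F_i,K_i^{\pm1}$, with $K_i$ self-adjoint and group-like and
$$
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i .
$$
By a representation we mean a finite dimensional unitary $U$-module with weights in $\PP$, where $K_i$ acts by $q^{(\alpha_i,\mu)}$ in weight $\mu$. Let $V_\lambda$ be irreducible of highest weight $\lambda$, with highest and lowest weight vectors $v_\lambda^\pm$ of norm one. We write $\lambda\to\infty$ if $(\lambda,\alpha_i)\to\infty$ for every $i$, and ``large'' is meant in this sense. For fixed $V$ and large $\lambda$ one has
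\begin{equation}\label{fusion}
V\otimes V_\lambda\cong V_\lambda\otimes V\cong\bigoplus_\nu V_{\lambda+\nu},
\end{equation}
where $\nu$ runs over the weights of $V$ with multiplicity.

The Hopf $*$-algebra $\mathbb{C}[G_q]$ is spanned by the functionals $c_{\xi,\eta}(x)=\bra\xi,x\eta\ket$ on $U$. We have $c_{\xi,\eta}c_{\xi',\eta'}=c_{\xi\otimes\xi',\eta\otimes\eta'}$ and $c^*(x)=\overline{c(S(x)^*)}$. As $G_q$ is coamenable, the completion $C(G_q)$ carries both the counit $\epsilon$ and the faithful Haar state $h$. For an orthonormal basis $e_k$ of $V$ with weights $\mu_k$, the matrix $u=(c_{e_k,e_l})$ is unitary and satisfies $\sum_lq^{2(\rho,\mu_l)}u_{kl}^*u_{kl}=q^{2(\rho,\mu_k)}$. Hence
\begin{equation}\label{coeff}
\|c_{\xi,\eta}\|\leq\min(1,q^{(\rho,\mu-\nu)})\,\|\xi\|\,\|\eta\|
\end{equation}
if $\xi$ and $\eta$ have weights $\mu$ and $\nu$, respectively.

Unless stated otherwise, $G_q$-$C^*$-algebras are separable and carry right coactions $\delta:A\to A\otimes C(G_q)$. The formulas $E_i\mapsto q_iF_i$, $F_i\mapsto q_i^{-1}E_i$, $K_i\mapsto K_i^{-1}$ identify $G_q$ with its opposite and preserve $T$, so all results hold for left coactions too. The spectral subalgebra $\S(A)$ is a $U$-module algebra under $x\cdot a=(\id\otimes x)\delta(a)$. On the spectral submodule $\S(\E)$ of an equivariant Hilbert module we have
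\begin{equation}\label{inner}
x\cdot\bra\xi,\eta\ket=\bra S(x_{(1)})^*\cdot\xi,x_{(2)}\cdot\eta\ket .
\end{equation}
The action on $\LH(V)$ is $x\cdot a=x_{(1)}aS(x_{(2)})$, so that the map $\LH(V)\to\LH(V\otimes V')$, $a\mapsto a\otimes1$ is equivariant. We regard $\KH(\H)\otimes A$ as the $G_q$-$C^*$-algebra $\KH(\H\otimes A)$.

The triangulated category $KK^{G_q}$ is universal for homotopy invariant, stable and split exact functors \cite{NV}. Extensions with an equivariant completely positive contractive section give exact triangles \cite{BS}. By averaging, the operators in Kasparov modules and in homotopies between them can be taken invariant.

We write $\res$ and $\ind$ for restriction to $T$ and induction from $T$. Thus $\ind(D)$ is the algebra of $T$-invariants in $D\otimes C(G_q)$, with coaction $\id\otimes\Delta$. Frobenius reciprocity \cite{NV} is the natural isomorphism
\begin{equation}\label{frob}
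KK^{G_q}(A,\ind D)\cong KK^T(\res A,D)
\end{equation}
given by restriction followed by $\id\otimes\epsilon$. The unit $\iota_A:A\to\ind\res A$ of this adjunction is the coaction.

\section{Quantisation of the flag manifold} \label{secquant}

The quantum flag manifold is the $G_q$-$C^*$-algebra $X=C(T\backslash G_q)=\ind(\mathbb{C})$. Its spectral subalgebra $\X$ is spanned by the $c_{\xi,\eta}$ with $\xi$ of weight zero. In this section we approximate $X$ by the algebras $\LH(V_\lambda)$.

The Berezin symbol $\sigma_\lambda:\LH(V_\lambda)\to\X$ is defined by $\sigma_\lambda(a)(x)=\bra v_\lambda^-,(x\cdot a)v_\lambda^-\ket$. It maps the rank one operator $\xi\bra\eta,\cdot\,\ket$ to $c_{v^-_\lambda,\xi}\,c_{v^-_\lambda,\eta}^*$, and it is equivariant, unital and completely positive. Let $J:V_{\mu+\lambda}\to V_\mu\otimes V_\lambda$ be the isometric intertwiner with $Jv^-_{\mu+\lambda}=v_\mu^-\otimes v_\lambda^-$.

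\begin{lemma}\label{symbol}
The map $\sigma_\lambda$ is injective, and each $f\in\X$ has a preimage $Q_\lambda(f)$ under $\sigma_\lambda$ for large $\lambda$. If $f=\sigma_\mu(a)$, then $Q_{\mu+\lambda}(f)=J^*(a\otimes1)J$. In particular $Q_\lambda(f)$ stays bounded as $\lambda\to\infty$.
\end{lemma}
\begin{proof}
The kernel is a submodule. For any $a$, the vector $(F_i\cdot a)v^-_\lambda$ is a nonzero multiple of $F_iav^-_\lambda$. So if $a$ is in the kernel, then $\bra v^-_\lambda,F_{i_1}\cdots F_{i_k}av^-_\lambda\ket=0$ for all $i_1,\dots,i_k$, that is, $av^-_\lambda=0$. Since $E_i\cdot a=E_ia-(K_i\cdot a)E_i$, the common null space of the elements of the kernel is stable under all $E_i$. It is therefore all of $V_\lambda$.

By \eqref{fusion}, an irreducible representation $V$ occurs in $\LH(V_\lambda)$ for large $\lambda$ with multiplicity equal to the dimension of its zero weight space. This is also its multiplicity in $\X$, which gives the second claim. Finally, $a\mapsto J^*(a\otimes1)J$ is equivariant and preserves the lowest weight vector states, so it preserves symbols.
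\end{proof}

For $d\in\mathbb{N}$ let $V_\lambda(d)\subset V_\lambda$ be the sum of the weight spaces of weights $w_0\lambda+\beta$ with $\beta$ of height at most $d$. We write $p_d$ for the projection onto this subspace.

\begin{lemma}\label{concentration}
For $f\in\X$ and $d\in\mathbb{N}$ we have $\|(Q_\lambda(f)-\epsilon(f))p_d\|\to0$ as $\lambda\to\infty$.
\end{lemma}
\begin{proof}
We first note that $\|F_ip_d\|$ is bounded independently of $\lambda$. Indeed, consider an irreducible $U_{q_i}(\mathfrak{sl}(2))$-module of dimension $n+1$. On the vector $k$ steps above the lowest one, $F_i^*F_i=K_i^{-1}E_iF_i$ acts by
$$
q_i^{n-2k}[k]_{q_i}[n-k+1]_{q_i}\leq q_i^{-k}[k]_{q_i}(1-q_i^2)^{-1},
$$
and only $k\leq d$ occurs in $V_\lambda(d)$.

Write $f=\sigma_\mu(a)$. By \cite[chapter 7]{Jantzen} there is an intertwiner $\hat R:V_\mu\otimes V_\lambda\to V_\lambda\otimes V_\mu$ given on vectors $\xi,\eta$ of weights $\nu,\nu'$ by
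$$
\hat R(\xi\otimes\eta)=q^{-(\nu,\nu')}\sum_{\beta\in\QQ^+}\Theta_\beta(\eta\otimes\xi).
$$
Here $\Theta_0=1$ and $\Theta_\beta\in U^-_{-\beta}\otimes U^+_\beta$, where $U^-$ and $U^+$ are generated by the $F_i$ and the $E_i$, respectively. Only finitely many $\beta$, depending on $\mu$, contribute. So for $\eta\in V_\lambda(d)$ we have $\|\hat R(\xi\otimes\eta)\|\leq Cq^{-(\nu,w_0\lambda)}\|\xi\|\|\eta\|$, with $C$ independent of $\lambda$.

The component $V_{\mu+\lambda}$ has multiplicity one, and evaluating on $v^-_\mu\otimes v^-_\lambda$ shows that $\hat R$ multiplies norms on it by $q^{-(\mu,\lambda)}$. Consequently
$$
\|J^*(\xi\otimes\eta)\|\leq q^{(\mu,\lambda)}\|\hat R(\xi\otimes\eta)\|\leq Cq^{(\nu-w_0\mu,-w_0\lambda)}\|\xi\|\|\eta\| .
$$
The exponent tends to infinity unless $\nu=w_0\mu$. If $e$ is the projection onto $\mathbb{C}v^-_\mu$, this means that $\|J^*((1-e)\otimes p_d)\|\to0$.

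Now $J$ maps $V_{\mu+\lambda}(d)$ into $V_\mu\otimes V_\lambda(d)$, and $b=a-\epsilon(f)$ satisfies $ebe=0$. Hence
$$
(Q_{\mu+\lambda}(f)-\epsilon(f))p_d=J^*\bigl(((1-e)b+eb(1-e))\otimes p_d\bigr)Jp_d
$$
tends to zero.
\end{proof}

We shall need completely positive maps in place of $Q_\lambda$. The intertwiner $\xi\mapsto c_{v^-_\lambda,\xi}$ is a multiple of an isometry $V_\lambda\to L^2(G_q)$. Compressing left multiplication by this isometry gives the Toeplitz quantisation $\tau_\lambda:X\to\LH(V_\lambda)$, an equivariant unital completely positive map.

\begin{prop}\label{toeplitz}
Let $f,g\in X$. The following operators tend to zero in norm as $\lambda\to\infty$.
\begin{enumerate}[a)]
\item $\tau_\lambda(f)\tau_\lambda(g)-\tau_\lambda(fg)$.
\item $(\tau_\lambda(f)-\epsilon(f))p_d$, for fixed $d$.
\item $(\tau_\lambda(f)\otimes1)I_\lambda-I_\lambda\tau_{\lambda+\nu}(f)$, for fixed $V$ and $\nu$ and any isometric intertwiners $I_\lambda:V_{\lambda+\nu}\to V_\lambda\otimes V$.
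\end{enumerate}
\end{prop}
\begin{proof}
We may assume $f,g\in\X$, and we first prove the assertions for $Q_\lambda$. In this case b) is lemma \ref{concentration}.

Suppose that $M$ is a representation and that $L_\lambda:M\to\LH(V_\lambda)$ are equivariant maps with $\bra v^-_\lambda,L_\lambda(m)v^-_\lambda\ket\to0$ for all $m$. Then $\sigma_\lambda L_\lambda(m)$ tends to zero in the finite dimensional space of those matrix coefficients of $M$ which lie in $\X$. The maps $Q_\lambda$ are uniformly bounded on this space, so $\|L_\lambda(m)\|\to0$.

By lemma \ref{concentration} this observation applies to $f\otimes g\mapsto Q_\lambda(f)Q_\lambda(g)-Q_\lambda(fg)$, which proves a). It applies also to $f\mapsto I_\lambda^*(Q_\lambda(f)\otimes1)I_\lambda-Q_{\lambda+\nu}(f)$, since $I_\lambda v^-_{\lambda+\nu}\in V_\lambda(d)\otimes V$ for some $d$ independent of $\lambda$. If $y$ is the operator in c), then expanding $y^*y$ and using a) now gives $y^*y\to0$.

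It remains to show that $\tau_\lambda(f)-Q_\lambda(f)\to0$. Write $v=v^-_\lambda$. The element $fc_{v,\xi}-c_{v,\tau_\lambda(f)\xi}$ is a sum of coefficients of other irreducible representations and of coefficients $c_{v',\xi'}$ of $V_\lambda$ with $v'\perp v$. By the orthogonality relations its product with $c_{v,\eta}^*$ is annihilated by $h$. Therefore
$$
h(\sigma_\lambda(\tau_\lambda(f)a))=h(f\sigma_\lambda(a))
$$
for all $a\in\LH(V_\lambda)$. The elements $f_\lambda=\sigma_\lambda\tau_\lambda(f)$ are bounded and lie in a fixed finite dimensional subspace of $\X$, and $\tau_\lambda(f)=Q_\lambda(f_\lambda)$. Taking $a=Q_\lambda(g)$ and using a) for $Q_\lambda$ we get $h(f_\lambda g)\to h(fg)$ for all $g\in\X$. As $h$ is faithful, $f_\lambda\to f$, and the claim follows.
\end{proof}

\section{Equivariant $KK$-theory for quantum flag manifolds} \label{secflag}

We now turn the maps $\tau_\lambda$ into equivariant $K$-homology classes and use them to identify $X$ in $KK^{G_q}$.

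Let $R=\mathbb{Z}[\PP]^W=KK^{G_q}(\mathbb{C},\mathbb{C})$ be the representation ring. By \eqref{frob} we have $KK^{G_q}(\mathbb{C},X)=R(T)=\mathbb{Z}[\PP]$, and we write $\beta^\nu$ for the class corresponding to $e^\nu$. Let $\chi:R(T)\to R$ be the $R$-linear map given by the Weyl character formula, so that $\chi(e^\lambda)=[V_\lambda]$ for $\lambda\in\PP^+$. We need two classical facts. There is a set $\Lambda\subset\PP$ with $|W|$ elements and $0\in\Lambda$ such that $(e^\nu)_{\nu\in\Lambda}$ is a basis of $R(T)$ over $R$, see \cite{Steinberg}. Moreover, the $R$-bilinear form $\chi(xy)$ on $R(T)$ is perfect \cite[proposition 1.6]{KL}.

Consider a sequence $(\H_n)_{n\in\mathbb{Z}}$ of representations, zero for $n\ll0$, together with equivariant unital completely positive maps $\Phi_n:X\to\LH(\H_n)$ which are asymptotically multiplicative as $n\to\infty$. Then
$$
\tilde X=\Bigl\{(f,(a_n))\in X\oplus\prod_n\LH(\H_n)\ \Big|\ \|a_n-\Phi_n(f)\|\to0\Bigr\}
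$$
is an extension of $X$ by $\bigoplus_n\LH(\H_n)$ with the completely positive section $f\mapsto(f,(\Phi_n(f)))$. The componentwise coaction makes $\tilde X$ a $G_q$-$C^*$-algebra, because it is algebraic on the dense span of the lifts of $\X$ and the finitely supported sequences. The spaces $\H_n$ identify the ideal in $KK^{G_q}$ with a direct summand of the trivial algebra $C_0(\mathbb{Z})$. So the boundary map of the extension gives a class
$$
\partial(\H,\Phi)\in KK^{G_q}(\Sigma X,C_0(\mathbb{Z})),
$$
which vanishes iff $\tilde X\to X$ has a right inverse in $KK^{G_q}$.

This class is unchanged by unitary equivalence and by perturbations of $\Phi_n$ which tend to zero pointwise. It is zero if almost all $\H_n$ vanish. It is additive under direct sums, by naturality of the boundary map applied to the fibre product of two such extensions over $X$. In particular, finitely many terms of the sequence can be changed at will. Naturality with respect to $a_n\mapsto a_n\otimes1$ gives
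\begin{equation}\label{tensorV}
\partial(\H\otimes V,\Phi\otimes1)=[V]\circ\partial(\H,\Phi),
\end{equation}
where $R$ acts diagonally on $C_0(\mathbb{Z})$.

For $\mu\in\PP$ take $\H_n=V_{n\rho+\mu}$ and $\Phi_n=\tau_{n\rho+\mu}$ when $n\rho+\mu$ is dominant, and $\H_n=0$ otherwise. Denote the resulting algebra and class by $\tilde X_\mu$ and $\partial_\mu$.

\begin{lemma}\label{boundary}
We have $\partial_\mu=0$ for all $\mu\in\PP$.
\end{lemma}
\begin{proof}
As $C_0(\mathbb{Z})$ is a direct sum of copies of $\mathbb{C}$, its endomorphisms in $KK^{G_q}$ are exactly the $R$-linear endomorphisms of $K_0^{G_q}(C_0(\mathbb{Z}))=R[t,t^{-1}]$. Here $t$ is the shift for which $t\circ\partial_\mu=\partial_{\mu+\rho}$. From \eqref{fusion}, \eqref{tensorV} and proposition \ref{toeplitz} c) we obtain $[V]\circ\partial_\mu=\sum_\nu\partial_{\mu+\nu}$, the sum being over the weights of $V$. Thus the additive map $e^\mu\mapsto\partial_\mu$ is $R[t,t^{-1}]$-linear, where $t$ acts on $R(T)$ as $e^\rho$.

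The polynomial
$$
p(t)=\prod_{w\in W}(t-e^{w\rho})\in R[t]
$$
annihilates $R(T)$, so $p(t)\circ\partial_\mu=0$. It is monic with constant term $\pm1$. Hence $R[t,t^{-1}]/(p)$ is free over $R$, and multiplication by $p$ has an $R$-linear left inverse. This left inverse is a morphism in $KK^{G_q}$, and we conclude $\partial_\mu=0$.
\end{proof}

Choose a right inverse $X\to\tilde X_\mu$ of the quotient map in $KK^{G_q}$. Composing it with evaluation at $n$ and the class of the module $V_{n\rho+\mu}$ we obtain $\alpha^{\mu,n}\in KK^{G_q}(X,\mathbb{C})$.

\begin{lemma}\label{pairing}
For $\mu,\nu\in\PP$ and all large $n$ we have $\alpha^{\mu,n}\circ\beta^\nu=\chi(e^{n\rho+\mu+w_0\nu})$.
\end{lemma}
\begin{proof}
Choose a representation $V$ having the weight $\nu$, with unitary $u\in\LH(V)\otimes C(G_q)$. Let $e_k$ be the rank one projections given by an orthonormal basis of weight vectors, of weights $\nu_k$. Then $\tilde e_k=u^*(e_k\otimes1)u$ is an invariant projection in $\LH(V)\otimes X$ with $(\id\otimes\epsilon)(\tilde e_k)=e_k$. So it represents $\beta^{\nu_k}$.

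The operators $(\id\otimes\tau_\lambda)(\tilde e_k)$ are self-intertwiners of $V\otimes V_\lambda$. By proposition \ref{toeplitz} a), for large $\lambda$ they are within distance $o(1)$ of invariant projections $e_{k,\lambda}$ with sum $1$. By part b), $e_{k,\lambda}-e_k\otimes1$ tends to zero on $V\otimes V_\lambda(d)$ for every $d$. For suitable $d$ this space contains all weight spaces of weight at most $w_0\lambda+\nu_k$, and on each of them the two projections eventually have the same rank. So the range of $e_{k,\lambda}$ has the weight $w_0\lambda+\nu_k$ and no smaller one. It therefore contains $V_{\lambda+w_0\nu_k}$. Summing over $k$ and comparing with \eqref{fusion} shows that it is isomorphic to $V_{\lambda+w_0\nu_k}$.

The projections $e_{k,n\rho+\mu}$ define a lift of $\beta^{\nu_k}$ to $K_0^{G_q}(\tilde X_\mu)$. Any other lift differs from this one by a class from the ideal, and such a class has only finitely many nonzero components. This proves the lemma.
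\end{proof}

\begin{theorem}\label{flag}
The morphism $\beta=(\beta^\nu)_{\nu\in\Lambda}:\mathbb{C}^{|W|}\to C(T\backslash G_q)$ is an isomorphism in $KK^{G_q}$.
\end{theorem}
\begin{proof}
Fix $n$ such that lemma \ref{pairing} applies to all $\mu,\nu\in\Lambda$. Both $(e^{n\rho+\mu})_{\mu\in\Lambda}$ and $(e^{w_0\nu})_{\nu\in\Lambda}$ are bases of $R(T)$ over $R$, so the matrix $(\alpha^{\mu,n}\circ\beta^\nu)$ is invertible. Hence there is $\alpha:X\to\mathbb{C}^{|W|}$ with $\alpha\circ\beta=\id$.

By \cite[theorem 1]{Yamashita}, $X$ is $KK^T$-equivalent to the classical flag manifold, and thus to $\mathbb{C}^{|W|}$ by the Bruhat decomposition and Bott periodicity. So $\res(\alpha)$ and $\res(\beta)$ are square matrices over the commutative ring $R(T)$, and it follows that $\res(\beta\circ\alpha)=\id$. By \eqref{frob}, restriction is injective on $KK^{G_q}(X,X)$. Therefore $\beta\circ\alpha=\id$.
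\end{proof}

\section{The $\gamma$-element and the assembly map} \label{secgamma}

In this section we deduce the positive part of the main result from theorem \ref{flag}. We follow the terminology of \cite[section 5]{Voigt}.

Let $\Gamma$ be a torsion-free discrete quantum group. Let $\bra\CI\ket\subset KK^\Gamma$ be the localising subcategory generated by the algebras $C_0(\Gamma)\otimes D$, and let $\CC$ consist of the objects which are zero in $KK$. By \cite{Meyer}, $\CC$ is the right orthogonal of $\bra\CI\ket$, and each $A$ sits in a unique exact triangle $\Sigma N\to\tilde A\to A\to N$ with $\tilde A\in\bra\CI\ket$ and $N\in\CC$. The assembly map $\mu_A$ is induced by $\Gamma\ltimes_\red\tilde A\to\Gamma\ltimes_\red A$.

\begin{definition}
We say that $\Gamma$ has a $\gamma$-element if $KK^\Gamma(N,P)=0$ for all $N\in\CC$ and $P\in\bra\CI\ket$.
\end{definition}

For groups this is the usual condition, see \cite[section 8]{MN}. It implies $KK^\Gamma\simeq\bra\CI\ket\times\CC$. The projection $\gamma_A$ of $A\cong\tilde A\oplus N$ onto $\tilde A$ is then a natural idempotent, and $\mu_A$ is split injective. The strong Baum-Connes conjecture $\bra\CI\ket=KK^\Gamma$ means that $\gamma_A=1$ for all $A$, which we abbreviate to $\gamma=1$.

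Assume now that the dual of $\Gamma$ is monoidally equivalent to $G_q$ in the sense of \cite{BdRV}. Then $\Gamma$ is torsion-free \cite{Voigtaut}, \cite{Voigt}. Let $\T\subset KK^{G_q}$ be the localising subcategory generated by the algebras with trivial action. By the Green-Julg theorem, its right orthogonal $\N$ consists of all $N$ such that $G_q\ltimes N\cong0$ in $KK$. According to \cite[section 8]{Voigt}, Baaj-Skandalis duality and the cotensor product with the bi-Galois object give an equivalence $KK^\Gamma\simeq KK^{G_q}$ which carries $\bra\CI\ket$ to $\T$, and hence $\CC$ to $\N$.

We also recall that $KK^T$ is generated by trivial algebras, and that $T\ltimes D\cong0$ in $KK$ implies $D\cong0$ in $KK^T$. Both facts express the strong conjecture for $\mathbb{Z}^r$.

\begin{prop}\label{induced}
Every induced algebra $\ind(D)$ lies in $\T$. For $P\in\T$, the morphism $\iota_P:P\to\ind\res P$ has a left inverse in $KK^{G_q}$.
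\end{prop}
\begin{proof}
For trivial $D$ we have $\ind(D)=D\otimes X\in\T$ by theorem \ref{flag}. The first claim follows since $\ind$ is triangulated and preserves direct sums.

For any $A$ let $\beta_A^\nu:A\to\ind\res A$ correspond under \eqref{frob} to $e^\nu\cdot\id_A$. Then $\beta_A=(\beta_A^\nu)_{\nu\in\Lambda}:A^{|W|}\to\ind\res A$ is a natural transformation between triangulated functors which preserve direct sums. For trivial $A$ it is the isomorphism $\id_A\otimes\beta$. Hence $\beta_P$ is invertible for all $P\in\T$, and $\iota_P=\beta^0_P$ is one of its components.
\end{proof}

The category $KK^{G_q}$ has no tensor product, and in \cite{Voigt} coefficients are handled by means of equivariance under the Drinfeld double. We pair left and right coactions instead.

\begin{prop}\label{crossed}
For every $G_q$-$C^*$-algebra $A$ we have $T\ltimes A\cong(G_q\ltimes A)^{|W|}$ in $KK$. In particular, $\res N\cong0$ in $KK^T$ for all $N\in\N$.
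\end{prop}
\begin{proof}
Put $A'=\KH(L^2(G_q))\otimes A$. Its fixed point algebras under $G_q$ and $T$ are stably isomorphic to $G_q\ltimes A$ and $T\ltimes A$, respectively. Left multiplication on $L^2(G_q)$ gives a unital equivariant $*$-homomorphism $j:C(G_q)\to M(A')$. For an algebra $D$ with a left coaction $\delta_D$ let
$$
F(D)=\{x\in A'\otimes D\mid(\delta\otimes\id)(x)=(\id\otimes\delta_D)(x)\}.
$$
The functor $F$ preserves split exact sequences and commutes with tensoring by $C[0,1]$.

To check stability, let $v\in M(C(G_q)\otimes\KH(\H))$ be a unitary corepresentation. The coaction on $D\otimes\KH(\H)$ is $x\mapsto v_{13}^*(\delta_D\otimes\id)(x)v_{13}$. The unitary $z=(j\otimes\id)(v)$ satisfies $(\delta\otimes\id)(z)=z_{13}v_{23}$. It follows that $x\mapsto z_{13}^*xz_{13}$ is an isomorphism
$$
F(D)\otimes\KH(\H)\cong F(D\otimes\KH(\H)),
$$
compatible with inclusions of corepresentations. So $F$ induces an additive functor from the Kasparov category of left coactions to $KK$.

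Clearly $F(\mathbb{C})=(A')^{G_q}$. Applying the counit to the last leg of the defining equation shows that $F(C(G_q))=\delta(A')$, and hence $F(C(G_q/T))\cong(A')^T$. The claim now follows from theorem \ref{flag} for left coactions.
\end{proof}

\begin{theorem}\label{positive}
Let $\Gamma$ be a discrete quantum group whose dual is monoidally equivalent to $G_q$. Then $\Gamma$ has a $\gamma$-element. If $\Gamma$ is amenable, then $\Gamma\ltimes_\red\tilde A\to\Gamma\ltimes_\red A$ is a $KK$-equivalence for every $A$.
\end{theorem}
\begin{proof}
Let $N\in\N$ and $P\in\T$. By proposition \ref{induced} and \eqref{frob}, the group $KK^{G_q}(N,P)$ embeds in $KK^T(\res N,\res P)$, which is zero by proposition \ref{crossed}. This proves the first claim.

For the second we must show that the crossed product of an object of $\CC$ is zero in $KK$. If $\Gamma$ is the dual of $G_q$, such a crossed product is an object of $\N$, and proposition \ref{crossed} applies. In general it is the cotensor product of some $N\in\N$ with the Galois object of the fibre functor defining $\Gamma$. If $\Gamma$ is amenable this fibre functor preserves dimensions, because the dimension function of a coamenable compact quantum group is determined by its fusion rules \cite[section 2.7]{NT}. By \cite{NYclass}, a dimension preserving unitary fibre functor for a coamenable quantum group factors through its maximal quantum subgroup of Kac type, and for $G_q$ this subgroup is $T$ by \cite{Tomatsu}. So the Galois object is induced from a Galois object for $T$, and our algebra is the cotensor product of the latter with $\res N$. This construction is a functor on $KK^T$ by \cite[section 8]{Voigt}, and $\res N\cong0$.
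\end{proof}

\section{Quantum symmetric spaces of split type} \label{secsym}

In this section and the next $G$ is simple. We introduce the $G_q$-$C^*$-algebra which will obstruct $\gamma=1$. For $G=SU(n)$ it is a deformation of $C(SO(n)\backslash SU(n))$.

The elements $Y_i=E_i+F_iK_i$ of $U$ satisfy
$$
Y_i^*=Y_i,\qquad\Delta(Y_i)=Y_i\otimes1+K_i\otimes Y_i,\qquad S(Y_i)^*=-Y_iK_i^{-1}.
$$
They generate Letzter's coideal subalgebra of split type. A vector in a $U$-module is called \emph{spherical} if it is annihilated by all $Y_i$, and a linear functional is called \emph{$Y$-invariant} if it vanishes on the images of all $Y_i$. A direct sum $M$ of representations is the direct sum of its spherical vectors and $\sum_iY_iM$. From \eqref{inner} we get
\begin{equation}\label{symmetric}
Y_i\cdot\bra K_i\cdot\xi,\eta\ket=\bra\xi,Y_i\cdot\eta\ket-\bra Y_i\cdot\xi,\eta\ket .
\end{equation}
So $Y_i$ is symmetric for the form $\omega(\bra\cdot,\cdot\ket)$ whenever $\omega$ is $Y$-invariant.

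Let $\B\subset\mathbb{C}[G_q]$ consist of the elements vanishing on $\sum_iY_iU$. It is a unital $*$-subalgebra, spanned by the $c_{\zeta,\eta}$ with $\zeta$ spherical. Its closure $B$ is a $G_q$-$C^*$-algebra with $\S(B)=\B$, and $\epsilon$ is $Y$-invariant on $\B$. Let $U_i\subset U$ be the Hopf subalgebra generated by $E_i$, $F_i$ and all $K_k^{\pm1}$.

\begin{lemma}\label{iwasawa}
Let $b\in\B$ be a weight vector with $\epsilon(b)=0$. If $E_k\cdot b=0$ for all $k$, then $b=0$. If $E_i\cdot b$ vanishes on $U_i$, then so does $b$.
\end{lemma}
\begin{proof}
Let $U^0$ be the algebra generated by the $K_k^{\pm1}$. Writing $F_kK_k=Y_k-E_k$ and commuting $E_k$ to the right, we find by induction on the degree in the $F_k$ that $U=\sum_kY_kU+U^0+\sum_kUE_k$. Likewise $U_i=Y_iU_i+U^0+U_iE_i$. In either case $b$ vanishes on all three summands.
\end{proof}

In particular a nonzero spherical vector in $V_\lambda$ is not orthogonal to $v_\lambda^+$, and it is unique up to a scalar. Since $Y_i$ is invertible on irreducible $U_{q_i}(\mathfrak{sl}(2))$-modules of even dimension, it can exist only for $\lambda\in2\PP^+$.

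For $\lambda\in2\PP^+$ let $m_\lambda=\sum_{\mu\in W\lambda}e^\mu$. The Macdonald polynomial $P_\lambda=\sum_\mu p_{\lambda\mu}e^\mu$ is obtained by orthogonalising $m_\lambda$ against the $m_\mu$ with $0\neq\lambda-\mu\in2\QQ^+$, with respect to the weight
\begin{equation}\label{weight}
\prod_{\alpha}\prod_{k\geq0}\frac{1-q_\alpha^{4k}e^{2\alpha}}{1-q_\alpha^{4k+2}e^{2\alpha}}
\end{equation}
on $T$, where $\alpha$ runs over all roots \cite{Macdonald}. We write $\xi^\mu$ for the component of weight $\mu$ of a vector $\xi$. The following is the split case of the main result of \cite{Letzter}, see section 1 and theorem 8.2 there.

\begin{theorem}[Letzter]\label{letzter}
For $\lambda\in2\PP^+$ there is a spherical unit vector $\zeta_\lambda\in V_\lambda$, and
$$
\|\zeta_\lambda^\mu\|^2=q^{(\rho,\lambda-\mu)}\,p_{\lambda\mu}\,\|\zeta_\lambda^\lambda\|^2
$$
for all $\mu$. In particular $\zeta_\lambda^\mu=0$ unless $\lambda-\mu\in2\QQ^+$.
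\end{theorem}

Let us explain how this matches the formulation in \cite{Letzter}. It is shown there that the restrictions $\sum_\mu\|\zeta^\mu_\lambda\|^2e^\mu$ of the zonal spherical functions $\varphi_\lambda=c_{\zeta_\lambda,\zeta_\lambda}$ to the torus agree with the $P_\lambda$ up to scalars and a translation independent of $\lambda$. The translation is read off from $\lambda=2\varpi_i$, where $Y_i\zeta_\lambda=0$ gives $\|\zeta_\lambda^{\lambda-2\alpha_i}\|^2=q_i^2\|\zeta_\lambda^\lambda\|^2$. Moreover $q$ is generic in \cite{Letzter}. The statement passes to all $q\in(0,1)$ by compactness of the unit sphere, since $V_\lambda$ and $P_\lambda$ depend continuously on $q$.

\begin{lemma}\label{tail}
Let $N$ be the number of positive roots. There is $C>0$ such that for all $\lambda\in2\PP^+$ and all weights $\mu$ of $V_\lambda$,
$$
\|\zeta_\lambda^\mu\|^2\leq C(1+(\rho,\lambda-\mu))^Nq^{(\rho,\lambda-\mu)},\qquad\|\zeta_\lambda^\lambda\|\geq C^{-1},\qquad\|\zeta_\lambda^{w_0\lambda}\|\geq C^{-1}q^{(\rho,\lambda)}.
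$$
\end{lemma}
\begin{proof}
Put $\theta=\prod_{\alpha>0}(1-e^{-2\alpha})$. The weight \eqref{weight} is $|\theta|^2$ times a strictly positive continuous function. In the weighted norm $\|P_\lambda\|\leq\|m_\lambda\|$, and $|m_\lambda|\leq|W|$. Hence $\theta P_\lambda$ is bounded in $L^2(T)$, and its coefficients are bounded independently of $\lambda$. Expanding $\theta^{-1}$ in geometric series, we express $p_{\lambda\mu}$ as a sum of at most $(1+(\rho,\lambda-\mu))^N$ of these coefficients. With theorem \ref{letzter} this gives the first estimate. Summing the formula of that theorem over $\mu$ gives the second, and the third follows from $p_{\lambda,w_0\lambda}=1$.
\end{proof}

The spherical vectors in $\B$ form a subalgebra $\Z$ with basis $\varphi_\lambda$. By theorem \ref{letzter}, restriction to $T$ identifies $\Z$ with a translate of $\mathbb{C}[2\PP]^W$. So $\Z$ is a polynomial algebra in $r$ variables. It need not be closed under the involution.

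For $\lambda\in2\PP^+$ put $a_\lambda=c_{\zeta_\lambda,v_\lambda^+}/\bra\zeta_\lambda,v_\lambda^+\ket$. This is the unique highest weight vector in $\B$ of weight $\lambda$ with $\epsilon(a_\lambda)=1$, and its spherical component is $\varphi_\lambda$. By uniqueness and lemma \ref{tail},
\begin{equation}\label{semigroup}
a_\lambda a_\mu=a_{\lambda+\mu},\qquad\sup_\lambda\|a_\lambda\|<\infty .
\end{equation}

\begin{lemma}\label{rankone}
Let $(\lambda,\alpha_i^\vee)=2$, $a=a_\lambda$ and $y=Y_i\cdot a$. Then $\epsilon(y)=0$ and $E_i\cdot y=\kappa a$ with $\kappa\neq0$. There is $a'\in\B$ of weight $\lambda-2\alpha_i$, with $\epsilon(a')=1$ and $E_k\cdot a'=0$ for $k\neq i$, such that
\begin{align}
Y_i\cdot(ya^m)&=\kappa(a-a')a^m+\kappa_my^2a^{m-1}\qquad(m\geq1),\label{rel1}\\
a'a&=a_{2\lambda-2\alpha_i}+\kappa'y^2\label{rel2}
\end{align}
for a bounded sequence of scalars $\kappa_m$ and a scalar $\kappa'$.
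\end{lemma}
\begin{proof}
We have $y=F_iK_i\cdot a$, so $K_i\cdot y=y$ and $E_i\cdot y=\kappa a$ with $\kappa=q_i^2[2]_{q_i}$. Define $a'=-\kappa^{-1}F_iK_i\cdot y$, so that $Y_i\cdot y=\kappa(a-a')$. Since $\epsilon$ is $Y$-invariant, $\epsilon(y)=0$ and $\epsilon(a')=1$. The elements $a,y,a'$ and their products are annihilated by $E_k$ for $k\neq i$.

We have $E_i\cdot(ay)=q_i^2\kappa a^2=q_i^2E_i\cdot(ya)$, so lemma \ref{iwasawa} gives
\begin{equation}\label{qcomm}
ay=q_i^2ya .
\end{equation}
Hence $Y_i\cdot a^m=\sum_{l<m}q_i^{2l}a^lya^{m-1-l}=\kappa_mya^{m-1}$ with $\kappa_m=\sum_{l<m}q_i^{4l}$, and \eqref{rel1} follows. Finally, $E_i\cdot(a'a)$ is a multiple of $ya$, and $E_i\cdot y^2=\kappa(1+q_i^2)ya$. So for suitable $\kappa'$ the element $a'a-\kappa'y^2$ is a highest weight vector with counit $1$. This is \eqref{rel2}.
\end{proof}

\begin{lemma}\label{weaknull}
Let $z=a_\lambda$ with $\lambda=2(\rho-\varpi_i)$. If $b\in\mathbb{C}[G_q]$ vanishes on $U_i$, then $bz^n\to0$ in the weak topology of the Banach space $C(G_q)$.
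\end{lemma}
\begin{proof}
The sequence is bounded by \eqref{semigroup}. Every state is an integral of pure states, so it suffices to show weak operator convergence in each irreducible representation. By \cite{LS} these are the representations $\pi_{w,t}=\pi_{i_1}\otimes\cdots\otimes\pi_{i_l}\otimes\pi_t$, for $w=s_{i_1}\cdots s_{i_l}$ reduced and $t\in T$. Here $\pi_t$ is evaluation at $t$, and $\pi_k$ is the standard representation of $C(SU_{q_k}(2))$ on $\ell^2(\mathbb{N})$. If $w\in\{1,s_i\}$, then $\pi_{w,t}(b)=0$. So assume otherwise, which means $w\lambda\neq\lambda$.

Give the $n$-th basis vector in the space of $\pi_k$ the degree $-n\alpha_k$. For $\xi,\eta$ of weights $\mu,\nu$, the operator $\pi_k(c_{\xi,\eta})$ is then homogeneous of degree $\mu-s_k\nu$. Twisting the grading of the $m$-th tensor factor by $s_{i_1}\cdots s_{i_{m-1}}$, we get a grading for which $\pi_{w,t}(c_{\xi,\eta})$ has degree $\mu-w\nu$.

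By lemma \ref{tail}, up to an error which is arbitrarily small uniformly in $n$, we may replace $\zeta_{n\lambda}$ in $z^n=a_{n\lambda}$ by the sum of its components of weights $n\lambda-\beta$ with $\beta$ in a fixed finite set. The corresponding operators have degrees $n(\lambda-w\lambda)-\beta$. Their matrix coefficients between two given homogeneous vectors vanish for large $n$. Thus $\pi_{w,t}(z^n)\to0$ weakly.
\end{proof}

\section{Property (T)} \label{secT}

Let $\Omega$ be the set of states on $B$ which are $Y$-invariant on $\B$ and multiplicative on $\Z$. It is weak$^*$ compact and metrisable, and it contains $\epsilon$. Its elements are the analogues of the positive definite spherical functions on the split real form of $G$, with $\epsilon$ corresponding to the trivial representation.

\begin{theorem}\label{propT}
If $G$ is simple of rank at least $2$, then $\epsilon$ is an isolated point of $\Omega$.
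\end{theorem}
\begin{proof}
Suppose that $\omega_n\to\epsilon$ in $\Omega$ with $\omega_n\neq\epsilon$.

\emph{Step 1: a tangent functional.} Choose free generators $h_1,\dots,h_r$ of $\Z$ in the kernel of $\epsilon$. A $Y$-invariant functional is determined by its restriction to $\Z$, so $t_n=\max_k|\omega_n(h_k)|>0$. After passing to a subsequence, the limit
$$
\psi=\lim_n t_n^{-1}(\omega_n-\epsilon)
$$
exists pointwise on $\B$. It is $Y$-invariant, and on $\Z$ it is a nonzero point derivation at $\epsilon$.

For an additive map $\ell:\PP\to\mathbb{C}$, differentiation along $T$ gives the point derivation
$$
\varphi_\lambda\mapsto\sum_\mu\ell(\mu)\|\zeta_\lambda^\mu\|^2=\ell(\lambda)+O(1),
$$
where the error is bounded independently of $\lambda$ by lemma \ref{tail}. So these derivations form an $r$-dimensional space, and there are no others. Hence there is $\ell\neq0$ with
\begin{equation}\label{linear}
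M=\sup_{\lambda\in2\PP^+}|\psi(a_\lambda)-\ell(\lambda)|<\infty .
\end{equation}
We fix $i$ and shall prove $\ell(\alpha_i)=0$. As $i$ is arbitrary, this is a contradiction.

\emph{Step 2: a representation.} On $\B_0=\B\cap\ker\epsilon$ the form
$$
\bra b,c\ket=\psi(b^*c)=\lim_nt_n^{-1}\omega_n(b^*c)
$$
is positive semidefinite, and $\bra xc,xc\ket\leq\|x\|^2\bra c,c\ket$ for $x\in\B$. So left multiplication defines a $*$-representation $\pi$ of $B$ on the associated Hilbert space. Each $Y_k$ preserves $\B_0$ and is symmetric by \eqref{symmetric}. Therefore
\begin{equation}\label{covariance}
\bra b,\pi(Y_k\cdot x)c\ket=\bra Y_k\cdot b,\pi(x)c\ket-\bra b,\pi(K_k\cdot x)(Y_k\cdot c)\ket
\end{equation}
for $x\in\B$ and $b,c\in\B_0$.

Put $\lambda=2(\rho-\varpi_i)$ and $z=a_\lambda$, and let
$$
\J=\{x\in\B\mid\pi(xz^n)\to0\text{ in the weak operator topology}\}.
$$
This is a left ideal, and it is stable under right multiplication by elements commuting with $z$. By lemma \ref{weaknull} it contains every $x\in\B$ which vanishes on $U_i$.

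Let $a=a_{2\varpi_i}$, and let $y=Y_i\cdot a$ and $\kappa$ be as in lemma \ref{rankone}. Since $Y_i\cdot z=0$ and $K_i\cdot z=z$, applying $Y_i$ to $za=az$ gives $zy=yz$.

\emph{Step 3: we claim that $y\in\J$.} By our assumption on $G$ there is $j\neq i$ with $(\alpha_i,\alpha_j)<0$. Apply lemma \ref{rankone} to $z$ and the index $j$, and call the resulting elements $\tilde y=Y_j\cdot z$ and $z'$. The weights of $U_iF_jv_\lambda^+$ lie in $\lambda-\alpha_j+\mathbb{Z}\alpha_i$, and those of $\zeta_\lambda$ lie in $\lambda-2\QQ$. So $\tilde y$ vanishes on $U_i$, and $\tilde y,\tilde y^2\in\J$.

Take $k=j$ and $x=\tilde yz^n$ in \eqref{covariance}. As $K_j\cdot x=q_j^{2n}x$, the right hand side tends to zero. By \eqref{rel1} and \eqref{semigroup} we conclude that $z-z'\in\J$.

We have $E_i\cdot z'=0$ and $K_i\cdot z'=sz'$, where $s=q^{-2(\alpha_i,\alpha_j)}\neq1$. By lemma \ref{iwasawa} the element $z'a-az'$ vanishes on $U_i$. Since
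$$
E_i\cdot(z'y-syz')=s\kappa(z'a-az'),
$$
the same lemma shows that $z'y-syz'$ vanishes on $U_i$. Consequently
$$
(1-s)yz=(z-z')y-sy(z-z')+(z'y-syz')\in\J,
$$
and thus $y\in\J$.

\emph{Step 4: conclusion.} For $b,c\in\B_0$ we now have
$$
\psi(b\,yz^n\,c)=\bra b^*,\pi(yz^n)c\ket\to0 .
$$
In particular $\psi(y^2(a_\mu-1)z^n)\to0$ for all $\mu$, and $\psi((a-1)y^2z^n)\to0$. By \eqref{qcomm},
$$
(a-1)y^2-q_i^4y^2(a-1)=(q_i^4-1)y^2,
$$
so $\psi(y^2z^n)\to0$ as well. Hence $\psi(y^2a_\mu z^n)\to0$ for every $\mu\in2\PP^+$.

Let $d=a_{4\varpi_i-2\alpha_i}$. Like $z$, it is annihilated by $Y_i$ and fixed by $K_i$. For $m\geq1$ and $k\geq0$, equations \eqref{rel1} and \eqref{rel2} give
$$
Y_i\cdot(ya^md^kz^n)=\kappa(a^{m+1}d^k-a^{m-1}d^{k+1})z^n+(\kappa_m-\kappa\kappa')y^2a^{m-1}d^kz^n .
$$
Applying $\psi$ we obtain $\psi((a^{m+1}d^k-a^{m-1}d^{k+1})z^n)\to0$ as $n\to\infty$. A telescoping sum yields
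$$
\lim_{n\to\infty}\bigl(\psi(a^{2m}z^n)-\psi(d^mz^n)\bigr)=0
$$
for every $m$. The weights of $a^{2m}z^n$ and $d^mz^n$ differ by $2m\alpha_i$, so \eqref{linear} shows $2m|\ell(\alpha_i)|\leq2M$ for all $m$. Thus $\ell(\alpha_i)=0$.
\end{proof}

\section{The strong Baum-Connes conjecture} \label{secstrong}

We now convert theorem \ref{propT} into an obstruction in $KK^{G_q}$. Until the statement of the main theorem, $G$ is simple of rank at least $2$. The first lemma reflects the nonamenability of the split real form.

\begin{lemma}\label{nonamenable}
There is no state $\omega$ on $\ind\res B$ which is $Y$-invariant on the spectral subalgebra and satisfies $\omega\circ\iota_B=\epsilon$.
\end{lemma}
\begin{proof}
Let $\omega$ be any $Y$-invariant state. Take $\lambda\in2\PP^+$, write $\zeta=\zeta_\lambda$, and let $\eta\in V_\lambda$ be a unit vector of weight $\mu$. The elements $c_{\zeta,\eta}\otimes c_{\eta,v}$ for $v\in V_\lambda$ lie in $\ind\res B$. The functional $v\mapsto\omega(c_{\zeta,\eta}\otimes c_{\eta,v})$ is $Y$-invariant, so it equals $t_\eta\bra\zeta,\cdot\,\ket$ with $t_\eta=\omega(c_{\zeta,\eta}\otimes c_{\eta,\zeta})$. We evaluate it at $\zeta$ and at $v_\lambda^-$, and use $\|c_{\eta,v_\lambda^-}\|\leq q^{(\rho,\mu+\lambda)}$ and lemma \ref{tail}. This gives
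$$
|t_\eta|\leq\|c_{\zeta,\eta}\|\min(1,Cq^{(\rho,\mu)})\leq C^{1/2}q^{(\rho,\mu)/2}\|c_{\zeta,\eta}\| .
$$
On the other hand, by \eqref{coeff} and lemma \ref{tail},
$$
\|c_{\zeta,\eta}\|\leq\sum_\nu\|\zeta^\nu\|\,q^{(\rho,\nu-\mu)/2}\leq f(\lambda)\,q^{(\rho,\lambda-\mu)/2}
$$
for a function $f$ of polynomial growth. Summing over an orthonormal basis of weight vectors $\eta$ we obtain
$$
|\omega(\iota_B(\varphi_\lambda))|\leq C^{1/2}\dim(V_\lambda)f(\lambda)\,q^{(\rho,\lambda)/2}.
$$
This tends to zero as $\lambda\to\infty$, whereas $\epsilon(\varphi_\lambda)=1$.
\end{proof}

Let $Z(G)\subset T$ be the centre of $G$.

\begin{prop}\label{counterexample}
Neither $B$ nor its fixed point algebra $B^{Z(G)}$ belongs to $\T$.
\end{prop}
\begin{proof}
We construct a map $\Index:KK^{G_q}(B,B)\to\mathbb{Z}$. Let $(\E,\pi,F)$ be an equivariant Kasparov $B$-$B$-module with $F$ invariant, and let $\H=\E\otimes_\epsilon\mathbb{C}$. We keep the notation $\pi$ and $F$ for the induced operators on this graded Hilbert space. By \eqref{symmetric}, the images in $\H$ of the spherical vectors of $\S(\E)$ and of $\sum_iY_i\cdot\S(\E)$ are orthogonal, and their sum is dense. Let $p$ be the projection onto the closure of the first image. It is even and commutes with $F$.

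For spherical $\xi\in\S(\E)$ and $b\in\B$ we have $\pi(Y_i\cdot b)\xi=Y_i\cdot(\pi(b)\xi)$. Hence
\begin{equation}\label{compress}
p\,\pi(Y_i\cdot b)\,p=0,
\end{equation}
and $\pi(\Z)$ preserves $p\H$. So $p\pi(\B)p=\pi(\Z)p$ is both self-adjoint and a commutative algebra. Let $\mathcal{A}$ be its closure. Each character of $\mathcal{A}$, composed with $b\mapsto p\pi(b)p$, is an element of $\Omega$. We obtain a $*$-homomorphism $C(\Omega)\to\mathcal{A}$ which maps the function $\omega\mapsto\omega(b)$ to $p\pi(b)p$, and it is determined by this property.

By theorem \ref{propT} the characteristic function of $\{\epsilon\}$ is continuous. Let $e\in\mathcal{A}$ be its image. The operators $[F,e]$, $e(F^2-1)$ and $e(F-F^*)$ are compact, and we define $\Index(\E,\pi,F)$ as the graded index of $eFe$ on $e\H$. The same construction, with $\epsilon\otimes\id$ in place of $\epsilon$, turns a homotopy into a Kasparov $\mathbb{C}$-$C[0,1]$-module, compatibly with evaluation. So $\Index$ is well defined on $KK^{G_q}(B,B)$. For $\E=B$ we have $\H=\mathbb{C}$ and $e=1$, whence $\Index(\id_B)=1$.

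We claim that $\Index(g\circ f)=0$ whenever $f:B\to P$ and $g:P\to B$ with $P\in\T$. We have $\iota_P\circ f=\ind\res(f)\circ\iota_B$, and $\iota_P$ has a left inverse by proposition \ref{induced}. So $g\circ f$ factors through $\iota_B$. It is therefore represented by a Kasparov module for which $\pi$ extends equivariantly to $\ind\res B$, and then \eqref{compress} holds for all $b\in\S(\ind\res B)$. A unit vector in $e\H$ would define a state excluded by lemma \ref{nonamenable}. Thus $e=0$, which proves the claim and shows $B\notin\T$.

Put $B'=B^{Z(G)}$ and regard $B$ as a Hilbert $B'$-module. Each nonzero $Z(G)$-isotypic component of $B$ contains, for some $\lambda$, the elements $c_k=c_{\zeta_\lambda,e_k}$ associated to an orthonormal basis of $V_\lambda$, and $\sum_kc_kc_k^*=1$. So the identity of this module is compact. Hence the evenly graded bimodule $B\otimes_{B'}B$ with $F=0$ defines an endomorphism of $B$ which factors through $B'$. The multiplication map exhibits $B$ as an equivariant direct summand of this bimodule, so its index is at least $1$. By the claim, $B'\notin\T$.
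\end{proof}

We arrive at the main result.

\begin{theorem}\label{main}
Let $G$ be a simply connected semisimple compact Lie group, let $q\in(0,1)$, and let $\Gamma$ be a discrete quantum group whose dual is monoidally equivalent to $G_q$.
\begin{enumerate}[a)]
\item $\Gamma$ has a $\gamma$-element. In particular $\mu_A$ is split injective for every $A$.
\item $\Gamma$ satisfies the strong Baum-Connes conjecture if and only if $G$ is a product of copies of $SU(2)$.
\item If $\Gamma$ is amenable, for instance if $\Gamma$ is the dual of $G_q$, then $\Gamma$ satisfies the Baum-Connes conjecture with arbitrary coefficients.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts a) and c) follow from theorem \ref{positive}. For b) we have to decide whether $\T=KK^{G_q}$.

Suppose $G=G'\times G''$ with $G'$ simple of rank at least $2$. Let $G_q$ act on the algebra $B$ for $G'$ through the first factor. Restriction to $G'_q$ preserves the localising subcategories generated by trivial algebras, so $B\notin\T$ by proposition \ref{counterexample}. The same applies to $B^{Z(G)}$.

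For $G=SU(2)^k$ we follow \cite{Voigt}, using left coactions. It is proved in section 4 there that $\mathbb{C}$ is a retract of $C(SU_q(2)/T)$ in the Kasparov category of the Drinfeld double. Taking exterior products gives the same statement for $G_q$. Forming the braided tensor product with an arbitrary $A$ shows that $A$ is a retract of $C(G_q/T)\boxtimes A\cong\ind\res A$, see \cite[theorem 3.6]{NV}. Hence $A\in\T$ by proposition \ref{induced}.
\end{proof}

\section{Applications} \label{secapp}

We conclude with a consequence for crossed products and two extensions of theorem \ref{main}.

\begin{cor}
Let $\Gamma$ be the dual of $G_q$. Then $\mathbb{C}\in\bra\CI\ket$. For every separable $\Gamma$-$C^*$-algebra $A$, the algebra $\Gamma\ltimes_\red A$ is stably isomorphic to a crossed product $\mathbb{Z}^r\ltimes D$ with $D\cong A^{|W|}$ in $KK$. In particular, if $A$ satisfies the universal coefficient theorem, then so does $\Gamma\ltimes_\red A$.
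\end{cor}
\begin{proof}
The object $\mathbb{C}$ corresponds to $C(G_q)=\ind(C(T))\in\T$. For the second claim take $D=T\ltimes\Gamma\ltimes_\red A$ and use proposition \ref{crossed} together with Takesaki-Takai duality.
\end{proof}

For groups, $\mathbb{C}\in\bra\CI\ket$ is equivalent to the strong conjecture. By theorem \ref{main} this equivalence fails for quantum groups.

Next let $Z\subset Z(G)$ be a subgroup and $H=G_q/Z$. These are the $q$-deformations of arbitrary connected semisimple compact Lie groups. To account for torsion, one replaces $\T$ by the localising subcategory $\T_H\subset KK^H$ generated by tensor products of finite dimensional $H$-$C^*$-algebras with trivial ones. It forms a complementary pair with its right orthogonal $\N_H$, see \cite{AS}.

\begin{theorem}\label{quotient}
For $N\in\N_H$ and $P\in\T_H$ we have $KK^H(N,P)=0$, and $N\cong0$ in $KK$. Moreover $\T_H=KK^H$ if and only if $G$ is a product of copies of $SU(2)$.
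\end{theorem}
\begin{proof}
Regard $H$-$C^*$-algebras as $G_q$-$C^*$-algebras. A $G_q$-equivariant Kasparov module between two of them, with invariant operator, decomposes according to the characters of $Z$. Taking the invariant part shows that the functor $KK^H\to KK^{G_q}$ is faithful. It maps $\T_H$ into $\T$, since finite dimensional $G_q$-$C^*$-algebras are direct sums of algebras $\LH(V)$ by torsion-freeness.

It also maps $\N_H$ into $\N$. Indeed, let $D$ be trivial, let $N\in\N_H$, and let $\E$ be a Kasparov $D$-$N$-module on which $Z$ acts by a character. If $Z$ acts on $V\neq0$ by the inverse character, then $V\otimes\E$ defines a class in $KK^H(\LH(V)\otimes D,N)=0$. Hence $[\E]=0$ in $KK^{G_q}$.

By faithfulness and the uniqueness of the approximating triangles, an $H$-$C^*$-algebra lies in $\T_H$ iff it lies in $\T$. All claims now follow from the results for $G_q$, with $B^{Z(G)}$ as the counterexample in higher rank.
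\end{proof}

Finally, let $G$ be simple and let $G_q^\tau$ be one of the twists of $G_q$ constructed in \cite{NYtwist}. It is a coamenable compact quantum group containing $T$, with the same characters on $T$ and the same quotient $H=G_q/Z(G)$ as $G_q$. Its representation category is obtained from that of $G_q$ by twisting the associator with a $3$-cocycle on $\PP/\QQ$. For $G=SU(2)$ one gets $SU_{\pm q}(2)$, so the following statement covers all free orthogonal quantum groups in the main theorem of \cite{Voigt}.

\begin{theorem}
Let $G$ be simple. Parts a) and b) of theorem \ref{main} remain true with $G_q^\tau$ in place of $G_q$, and the dual of $G_q^\tau$ satisfies the Baum-Connes conjecture with arbitrary coefficients.
\end{theorem}
\begin{proof}
For irreducible $V$, the twist only rescales the product of the algebra $V\otimes\bar V$ in the representation category of $H$. So the $H$-$C^*$-algebras $\LH(V)$ for $G_q$ and for $G_q^\tau$ are isomorphic, and the proof of theorem \ref{quotient} applies to the functor $KK^H\to KK^{G_q^\tau}$. It shows that an $H$-$C^*$-algebra lies in $\T_H$ iff it lies in the localising subcategory $\T^\tau\subset KK^{G_q^\tau}$ generated by trivial algebras. Thus $X\in\T^\tau$, and $B^{Z(G)}\notin\T^\tau$ in higher rank. Together with \cite{Voigt} for $SU_{\pm q}(2)$ this gives b).

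The morphism $\beta:\mathbb{C}^{|W|}\to X$ for $G_q^\tau$ is an isomorphism on equivariant $K$-theory by the choice of $\Lambda$. Both crossed products are direct sums of algebras of compact operators, so $G_q^\tau\ltimes\beta$ is a $KK$-equivalence. The cone of $\beta$ therefore lies in both $\T^\tau$ and its right orthogonal, and $\beta$ is invertible. The same argument works for left coactions. So theorem \ref{flag} holds for $G_q^\tau$ on both sides, and the proofs in section \ref{secgamma} give the remaining assertions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arano} Y. Arano, Comparison of unitary duals of Drinfeld doubles and complex semisimple Lie groups, Comm. Math. Phys. 351 (2017).

\bibitem{AS} Y. Arano and A. Skalski, On the Baum-Connes conjecture for discrete quantum groups with torsion and the quantum Rosenberg conjecture, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{BS} S. Baaj and G. Skandalis, $C^*$-alg\`ebres de Hopf et th\'eorie de Kasparov \'equivariante, $K$-Theory 2 (1989).

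\bibitem{BCH} P. Baum, A. Connes and N. Higson, Classifying space for proper actions and $K$-theory of group $C^*$-algebras, Contemp. Math. 167 (1994).

\bibitem{BGN} S. Bhattacharjee, O. Giselsson and S. Neshveyev, Cartan subproduct systems, arXiv:2512.17690.

\bibitem{BdRV} J. Bichon, A. De Rijdt and S. Vaes, Ergodic coactions with large multiplicity and monoidal equivalence of quantum groups, Comm. Math. Phys. 262 (2006).

\bibitem{DeCommer} K. De Commer, Quantisation of semisimple real Lie groups, preprint, 2024.

\bibitem{FM} A. Freslon and R. Martos, Torsion and $K$-theory for some free wreath products, Int. Math. Res. Not. (2020).

\bibitem{HK} N. Higson and G. Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, Invent. Math. 144 (2001).

\bibitem{Jantzen} J. C. Jantzen, Lectures on quantum groups, Graduate Studies in Mathematics 6, Amer. Math. Soc., 1996.

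\bibitem{KL} D. Kazhdan and G. Lusztig, Proof of the Deligne-Langlands conjecture for Hecke algebras, Invent. Math. 87 (1987).

\bibitem{Kuperberg} G. Kuperberg, Jaeger's Higman-Sims state model and the $B_2$ spider, J. Algebra 195 (1997).

\bibitem{Letzter} G. Letzter, Quantum zonal spherical functions and Macdonald polynomials, Adv. Math. 189 (2004), arXiv:math/0210447.

\bibitem{LS} S. Levendorskii and Y. Soibelman, Algebras of functions on compact quantum groups, Schubert cells and quantum tori, Comm. Math. Phys. 139 (1991).

\bibitem{Macdonald} I. G. Macdonald, Orthogonal polynomials associated with root systems, S\'em. Lothar. Combin. 45 (2000), B45a.

\bibitem{Meyer} R. Meyer, Homological algebra in bivariant $K$-theory and other triangulated categories II, Tbil. Math. J. 1 (2008).

\bibitem{MN} R. Meyer and R. Nest, The Baum-Connes conjecture via localisation of categories, Topology 45 (2006).

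\bibitem{MNcompact} R. Meyer and R. Nest, An analogue of the Baum-Connes isomorphism for coactions of compact groups, Math. Scand. 100 (2007).

\bibitem{NT} S. Neshveyev and L. Tuset, Compact quantum groups and their representation categories, Cours Sp\'ecialis\'es 20, Soc. Math. France, 2013.

\bibitem{NYtwist} S. Neshveyev and M. Yamashita, Twisting the $q$-deformations of compact semisimple Lie groups, J. Math. Soc. Japan 67 (2015).

\bibitem{NYclass} S. Neshveyev and M. Yamashita, Classification of non-Kac compact quantum groups of $SU(n)$ type, Int. Math. Res. Not. (2016), arXiv:1405.6574.

\bibitem{NV} R. Nest and C. Voigt, Equivariant Poincar\'e duality for quantum group actions, J. Funct. Anal. 258 (2010).

\bibitem{Steinberg} R. Steinberg, On a theorem of Pittie, Topology 14 (1975).

\bibitem{Tomatsu} R. Tomatsu, A characterization of right coideals of quotient type and its application to classification of Poisson boundaries, Comm. Math. Phys. 275 (2007).

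\bibitem{VaV} S. Vaes and R. Vergnioux, The boundary of universal discrete quantum groups, exactness, and factoriality, Duke Math. J. 140 (2007).

\bibitem{VeV} R. Vergnioux and C. Voigt, The $K$-theory of free quantum groups, Math. Ann. 357 (2013).

\bibitem{Voigt} C. Voigt, The Baum-Connes conjecture for free orthogonal quantum groups, Adv. Math. 227 (2011), arXiv:0911.2999.

\bibitem{Voigtaut} C. Voigt, On the structure of quantum automorphism groups, J. Reine Angew. Math. 732 (2017).

\bibitem{VY} C. Voigt and R. Yuncken, Equivariant Fredholm modules for the full quantum flag manifold of $SU_q(3)$, Doc. Math. 20 (2015).

\bibitem{Yamashita} M. Yamashita, Equivariant comparison of quantum homogeneous spaces, Comm. Math. Phys. 317 (2013), arXiv:1109.2991.

\end{thebibliography}

\end{document}
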